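\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\SCS}{SCS}
\DeclareMathOperator{\dfc}{def}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Zero-rate thresholds for list decoding from deletions and insertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Binary codes of positive rate can be list decoded from any fraction of deletions below $\frac12$ using lists of constant size. Guruswami, He, and Li showed that lists of size one fail before $\frac12$. It has been open whether some fixed list size, even two, works all the way up to $\frac12$. We show that none does, and that the list size needed for a $\frac12-\eps$ fraction of deletions is polynomial in $1/\eps$: it is at least $\eps^{-\Omega(1)}$ and at most about $1/(4\eps)$. The upper bound is quadratically smaller than what random codes need. For a $1-\eps$ fraction of insertions we determine the list size up to a logarithmic factor, between $\Omega(1/\eps)$ and $O(\eps^{-1}\log(1/\eps))$. We also show that the insertion threshold for lists of size two is exactly $\frac12$.

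Our starting point is the method that He and Li used to approximate binary longest common subsequence: find the scale at which a string oscillates, match ones by default, and switch to zeros where they are dense. To run it on many strings at once, we prove a new structure lemma and let the strings vote on each switch in a way that keeps their positions independent.
\end{abstract}

\section{Introduction}

In this paper we bound the list size that a binary code needs in order to withstand nearly the largest possible fraction of deletions or insertions. A code $C\subseteq\{0,1\}^n$ is list decodable from $pn$ deletions with list size $L$ if any $L+1$ distinct codewords have longest common subsequence (LCS) shorter than $(1-p)n$. It is list decodable from $\gamma n$ insertions with list size $L$ if any $L+1$ distinct codewords have shortest common supersequence (SCS) longer than $(1+\gamma)n$. The \emph{zero-rate thresholds} $p_L$ and $\gamma_L$ are the suprema of the $p$ and $\gamma$ for which such codes exist with size $2^{\Omega(n)}$ for infinitely many $n$. Both are nondecreasing in $L$. Deleting the minority symbol shows that $p_L\le\frac12$. The word $(01)^n$ contains every string of length $n$, so $\gamma_L\le1$.

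For bit flips, the corresponding thresholds were determined by Blinovsky \cite{Bli86} and equal $\frac12-\Theta(L^{-1/2})$; see \cite{RYZ22} for larger alphabets. Much less is known for deletions and insertions. For unique decoding we have $p_1=\gamma_1$, and the published bounds are $\sqrt2-1\le p_1\le\frac12-10^{-40}$ \cite{BGH17,GHL22}. Guruswami and Wang \cite{GW17} showed that $p_L\to\frac12$. Li, Ren, and Wen \cite{LRW25} showed that random codes reach exactly $\frac12-\Theta(L^{-1/2})$, as for bit flips. Guruswami, Haeupler, and Shahrasbi \cite{GHS20} handled every insertion fraction below $1$ with slowly growing lists. Their inner code, of logarithmic size, has list size $O(\eps^{-3})$ at distance $\eps$ from the limit. Recent work on list-decoding capacity \cite{CDR26} does not fix the list size. To our knowledge, the trivial upper bounds have not been improved for any $L\ge2$.

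\begin{question}\label{q:main}
Is $p_L<\frac12$, and is $\gamma_L<1$, for every fixed $L$? If so, how quickly do these thresholds approach their limits?
\end{question}

We show that both inequalities hold and that the convergence is polynomial.

\begin{theorem}\label{thm:del}
There is an absolute constant $A$ such that, for every $L\ge1$,
\[
\frac12-\frac1{4L+2}\;\le\;p_L\;\le\;\frac12-\frac1{(L+1)^A}.
\]
\end{theorem}

\begin{theorem}\label{thm:ins}
We have $\gamma_2=\frac12$. For every $L\ge1$,
\[
1-\frac{5+\ln L}{2L+2}\;\le\;\gamma_L\;\le\;1-\frac2{L+3}.
\]
\end{theorem}

Thus the best deletion codes need lists of size $O(1/\eps)$, whereas random codes need $\Theta(1/\eps^2)$. This differs from the case of bit flips, where random codes are optimal. We do not determine the exponent in Theorem~\ref{thm:del}, and our $A$ is large. In Theorem~\ref{thm:ins} a logarithmic gap remains.

Our techniques come from He and Li \cite{HL23}, who built on \cite{GHL22} to beat the trivial approximation for binary LCS. Their structure lemma says that a string either has a long imbalanced interval or oscillates at a definite scale. In the second case, they match ones by default and switch to zeros at ``flags,'' which mark intervals dense in zeros. This gains on one string while asking very little of the other. We follow the same plan: fix a scale, use the flags of one string, and pass information between strings of the same type.

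The obstacle is the number of strings. Among $k$ strings, all $k$ may be favorable only an exponentially small fraction of the time. Switching when they are favorable \emph{on average} is more promising, but each switch moves the $k$ pointers, and might steer them to positions where the surpluses always cancel. Sections~\ref{sec:struct} and~\ref{sec:vote} overcome this.

Our codes are the concatenated codes of \cite{BGH17} in their simplest form, with the periodic inner words of Bukh and Ma \cite{BM14}. For $L=1$ our bound is the known value $\frac13$ for these codes. The analysis for insertions refines a variance argument of \cite{GHS20}.

A projection argument from \cite{GHL22} carries the upper bound to larger alphabets.

\begin{corollary}\label{cor:q}
Over an alphabet of size $q\ge2$, the zero-rate threshold for list decoding from deletions with list size $L$ is at most $1-\big(1+2(L+1)^{-A}\big)/q$.
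\end{corollary}

\section{Preliminaries}

Throughout, $k=L+1$ is the number of strings. Constants in $O(\cdot)$ are absolute.

\paragraph{Strings.}
We allow runs of any positive real length. A string is thus a $\{0,1\}$-valued step function on an interval, and a subsequence is obtained by deleting finitely many subintervals. A string is \emph{ordinary} if its runs have integer lengths. We write $y[I]$ for the restriction of $y$ to $I$, and $0(y),1(y)$ for the amounts of zeros and ones. The \emph{imbalance} of $y$ is $|0(y)-1(y)|$.

\begin{lemma}\label{lem:round}
Allowing real run lengths does not change the LCS or the SCS of ordinary strings.
\end{lemma}
\begin{proof}
Given $z$, choose $\alpha\in[0,1)$ uniformly. Mark each point of $z$ at which the amount of its own symbol seen so far is $\alpha$ modulo $1$. The marks spell an ordinary string $z'$ with $\E|z'|=|z|$. Let $x$ be ordinary. If $z$ is a subsequence of $x$, then the part of $z$ placed in one letter of $x$ almost surely carries at most one mark. So $z'$ is a subsequence of $x$. If $x$ is a subsequence of $z$, then each letter $b$ of $x$ is spread over its own interval of $z$, which almost surely contains a marked $b$. So $x$ is a subsequence of $z'$.
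\end{proof}

\paragraph{Periodic strings.}
A \emph{random point} of a periodic string is uniform over a period. We write $c_0$ for a quantity that may depend on the periodic strings at hand, but not on the intervals chosen in them. It may change from line to line.

We often measure progress by counting ones. \emph{Position $u$} is the last point at which the amount of ones, counted from the origin, equals $u$. Let $u+D(u)$ be the amount of zeros up to position $u$. This is a nondecreasing, right-continuous function of $u$. The stretch from position $u$ to position $u+r$ has $r$ ones and $r+D(u+r)-D(u)$ zeros. If a period has imbalance zero, we call the string \emph{balanced}. Then $D$ is periodic, and a \emph{random position} is a uniform $u$ modulo that period.

\paragraph{Low-rank matrices.}
We use a form of the determinant argument known from linear bandits \cite{APS11,RV13}.

\begin{lemma}\label{lem:rank}
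Let $v_1,\dots,v_N,w_1,\dots,w_N\in\mathbb R^d$ satisfy $\|v_i\|\le B_1$, $\|w_i\|\le B_2$, and $|\langle v_i,w_j\rangle|\le\eps$ for all $i<j$. Then $|\langle v_j,w_j\rangle|>\eps\sqrt{2N}$ for at most $d\log_2(1+B_1^2B_2^2/\eps^2)$ indices $j$.
\end{lemma}
\begin{proof}
Put $\mu=N\eps^2/B_2^2$ and $S_j=\mu I+\sum_{i<j}v_iv_i^T$, so that $w_j^TS_jw_j\le2N\eps^2$. If $|\langle v_j,w_j\rangle|>\eps\sqrt{2N}$, then Cauchy--Schwarz gives $v_j^TS_j^{-1}v_j>1$, and hence $\det S_{j+1}>2\det S_j$. The determinants never decrease, and $\det S_{N+1}/\det S_1\le(1+NB_1^2/\mu)^d$.
\end{proof}

\section{Proof sketch}

We sketch the upper bound in Theorem~\ref{thm:del}. Suppose that in a code of positive rate, any $k$ codewords have LCS barely above $n/2$.

We first choose $k$ codewords with the same local statistics and differentiate the table of LCS values of their prefixes. This yields $k$ periodic strings and a \emph{price} $\lambda_j$ for each, such that no common subsequence is noticeably longer than the priced amount of ones that it passes. Matching ones breaks even. It now suffices to find a strategy that makes a profit, and we need not keep the pointers aligned.

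Next we prove a structure lemma. We pick the scale $\ell$ at which the most expensive string has a small, prescribed relative imbalance. That string has almost no strong flags at this scale, since switching to zeros at them would be profitable. It also has almost no oscillation at much finer scales. Otherwise, a rank argument finds a profitable run of zeros from most of the pointer positions that we reach. Since the strings have the same statistics, all of them share these two properties.

Finally, the strings vote. Let $\zeta_j$ be the surplus of zeros just ahead of pointer $j$, and let $S=\sum_j\zeta_j$. We match zeros when $S$ exceeds a threshold $\theta$. Beyond a common amount, the subsequence grows by $(S-\theta)^+$, while pointer $j$ advances by only $(S-\zeta_j-\theta)^+$. This advance does not depend on the position of pointer $j$ itself. Such moves preserve the uniform distribution, so the pointers stay independent forever. Jensen's inequality then gives a profit. The absence of fine oscillation ensures that the zeros really fit.

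For insertions, a vote of the same kind works without any structure lemma.

\section{Reduction to periodic strings}

The next lemma plays the role that regularity lemmas for strings play in \cite{APP13,GHL22}.

\begin{lemma}\label{lem:model}
Fix $k\ge2$ and a family of binary codes of positive rate with lengths $n\to\infty$.
\begin{enumerate}
\item[(a)] Suppose any $k$ distinct codewords have LCS at most $(\frac12+g)n$, where $g>0$ is small. Then there are an integer $\ell_0$, ordinary strings $y_1,\dots,y_k$ with a common period $w\ge\ell_0/g^3$ divisible by $\ell_0$, and prices $\lambda_j\ge0$ with $\sum_j\lambda_j=\frac12\pm O(g)$, such that:
\begin{enumerate}
\item[(i)] $\LCS(y_1[I_1],\dots,y_k[I_k])\le\sum_j\lambda_j|I_j|+c_0$ for all intervals $I_j$;
\item[(ii)] the consecutive length-$\ell_0$ blocks of each $y_j$ have average imbalance $O(g)\ell_0$;
\item[(iii)] the laws of the windows of length $10\ell_0/g$ at a random point of $y_1,\dots,y_k$ are within total variation distance $O(g)$ of each other.
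\end{enumerate}
\item[(b)] Suppose any $k$ distinct codewords have SCS at least $\alpha n$. Then for every small $\tau>0$ there are periodic strings $y_j$ whose densities of ones differ by at most $\tau$, and reals $|\lambda_j|\le1$ with $\sum_j\lambda_j\ge\alpha-\tau$, such that $\SCS(y_1[I_1],\dots,y_k[I_k])\ge\sum_j\lambda_j|I_j|-c_0$ for all intervals $I_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let the rate be at least $R>0$. Choose $\ell_0$ with $\log_2(\ell_0+1)<R\ell_0/2$, and put $W=\lceil10\ell_0/g\rceil+1$. Cut $[0,n]$ into \emph{blocks} of length $\ell_0$ and, separately, into \emph{segments} of length $\lceil\sqrt n\rceil$. The \emph{type} of a codeword records the number of ones in each block, and the frequency of each length-$W$ word in each segment. There are at most $2^{Rn/2+o(n)}$ types. So for large $n$, some distinct codewords $x_1,\dots,x_k$ share a type.

For $s\in[0,1]$, let $\beta_n(s)\ell_0$ be the imbalance of the block containing $sn$. Let the vector $\Phi_n(s)$ consist of $\beta_n(s)$ and the frequencies in the segment containing $sn$. Put
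\[
F_n(s_1,\dots,s_k)=\tfrac1n\LCS(x_1[0,s_1n],\dots,x_k[0,s_kn]).
\]
This function is nondecreasing and $1$-Lipschitz in each variable. Along a subsequence, $F_n\to F$ uniformly and $\Phi_n\to\Phi$ weakly in $L^2$. Write $\beta$ for the limit of $\beta_n$. By Lemma~\ref{lem:round}, $F(\mathbf1)\le\frac12+g$. Matching the majority symbol in each block shows that $\int\beta\le2g$.

Let $p=v+s\mathbf1$, with $v\in[0,\sigma]^k$ and $s\in[0,1-\sigma]$ uniform. By the theorems of Rademacher and Lebesgue, almost surely $F$ is differentiable at $p$ and every $p_j$ is a Lebesgue point of $\Phi$. As $\sigma\to0$,
\[
\E\sum_j\partial_jF(p)\to F(\mathbf1),\qquad\E\beta(p_1)\to\int\beta,\qquad\E\|\Phi(p_i)-\Phi(p_j)\|_1\to0.
\]
The first limit follows by integrating along lines in direction $\mathbf1$. The third is continuity of translation in $L^1$. All these variables are bounded, so we can fix such a point $p$ at which
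\[
\sum_j\partial_jF(p)+\beta(p_1)\le\tfrac12+4g\quad\text{and}\quad\|\Phi(p_i)-\Phi(p_j)\|_1\le g\ \text{ for all }i,j.
\]

Take $\kappa>0$ small and then $n$ large. Let $y_j$ be the periodic extension of the substring of $x_j$ that starts at $p_jn$ and has length $w=\kappa n$, both rounded to multiples of $\ell_0$. The statistics of $y_j$ are within $g$ of $\Phi(p_j)$, which gives (iii). On the product of these $k$ substrings, the table of prefix LCS values is within $gw/(2k)$ of an affine function with gradient $\nabla F(p)$. Common subsequences can be concatenated, so intervals $I_j$ inside single periods have LCS at most $\sum_j\partial_jF(p)|I_j|+gw/k$.

For general intervals, cut a common subsequence whenever some $y_j$ starts a new period. There are at most $1+\sum_j(|I_j|/w+1)$ pieces. This gives (i) with $\lambda_j=\partial_jF(p)+g/k$. The densities of the $y_j$ agree up to $O(g)$, so matching the majority symbol of $y_1$ shows that $\sum_j\lambda_j\ge\frac12-O(g)$. Hence $\beta(p_1)=O(g)$, which gives (ii).

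(b) Repeat the argument with SCS in place of LCS. The type and $\Phi_n$ now record only the density of ones in each segment. We have $F(\mathbf1)\ge\alpha$, and we choose $p$ with $\sum_j\partial_jF(p)\ge\alpha-\tau/2$ and with the $\Phi(p_j)$ within $\tau/2$ of each other. Supersequences can be concatenated, so the SCS of $k$ intervals is \emph{at least} the corresponding increment of the table. Cutting at period boundaries as before gives the claim with $\lambda_j=\partial_jF(p)-\tau/(2k)$.
\end{proof}

\section{Structure lemma}\label{sec:struct}

\subsection{Statement}

Section~\ref{sec:vote} uses only the statement of the following lemma. We write $D_j$ for the function $D$ of the string $y_j$.

\begin{lemma}[Structure Lemma]\label{lem:struct}
Let $k$ be sufficiently large, and put $g=k^{-4000}$, $g'=k^{-2400}$ and $\ell=k^{770}$. Suppose that in some family of codes of positive rate, any $k$ distinct codewords have LCS at most $(\frac12+g)n$. Then there are balanced periodic strings $y_1,\dots,y_k$, prices $\lambda_1\ge\dots\ge\lambda_k\ge0$ with sum $1$, and $a\in(0,\ell]$ with the following properties. Expectations are over a random position $u$.
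\begin{enumerate}
\item[(S1)] $\LCS(y_1[I_1],\dots,y_k[I_k])\le(1+g')\sum_j\lambda_j\,1(y_j[I_j])+c_0$ for all intervals $I_j$.
\item[(S2)] $|D_j(u')-D_j(u)|\le1$ whenever $|u'-u|\le3\ell$.
\item[(S3)] $\E|D_1(u+a)-D_1(u)|\ge k^{-3}/2$.
\item[(S4)] $\E|D_j(u+r)-D_j(u)|\le k^{-11}$ for all $j$ and all $0\le r\le2k$.
\end{enumerate}
\end{lemma}

\subsection{Choosing the scale}

Start from the strings of Lemma~\ref{lem:model}(a), ordered so that $\lambda_1$ is largest. Then $\lambda_1\ge1/(3k)$, and each string has density $\frac12\pm O(g)$. Put $\eta=k^{-773}$. In this subsection and the next, $\ell$ denotes a scale in the original units. We rescale at the end of Section~\ref{ssec:flags}.

Suppose $y(t)=b$, and read $y$ from $t$ until $a$ units of $b$ have been seen. If $a'$ units of the other symbol were seen on the way, the \emph{deficit} at $t$ is $(a-a')^+$. It is at most $a$ and depends only on $y[t,t+2a]$. Let $\dfc_{b,a}(y)$ be the expected deficit at a random point $t$, counted as $0$ when $y(t)\ne b$. Define the nondecreasing function
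\[
m(\ell)=\sup\{\dfc_{b,a}(y_1):b\in\{0,1\},\ a\le\ell\}.
\]
For $\ell\le\frac12$ we have $m(\ell)\ge\ell/4$, since $y_1$ is ordinary. A positive deficit is the imbalance of an interval of length at most $2a$ starting at $t$. So (ii) gives $m(\ell)\le2\ell_0+O(g)\ell$, which is less than $\eta\ell$ at $\ell=\ell_0/g$. Halving $\ell$ repeatedly, we find $\ell\le\ell_0/g$ with
\[
h\le m(\ell)\le2h,\qquad\text{where }h=\eta\ell.
\]
After exchanging the two symbols if necessary, we fix $a\le\ell$ with $\dfc_{1,a}(y_1)\ge h/2$. By (iii),
\begin{equation}\label{eq:def}
\dfc_{b,a'}(y_j)\le3h\qquad\text{for all }j,\ b,\text{ and }a'\le\ell.
\end{equation}

\subsection{Strong flags are rare}\label{ssec:flags}

Call a point $t$ a \emph{flag} of $y_j$ if some subinterval of $[t,t+\ell]$ has imbalance at least $12k^2h$ in $y_j$.

\begin{lemma}\label{lem:flags}
In each $y_j$, a random point is a flag with probability $O(g/\eta)$.
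\end{lemma}
\begin{proof}
By (iii) it suffices to treat $y_1$. Let $\pi$ be the probability and let $T$ be large. Tile $[0,T]$ by intervals of length $\ell$ with a random offset. This yields $\nu\ge\pi T/(2\ell)-c_0$ disjoint intervals of length at most $\ell$, each with a surplus of at least $12k^2h$ of the same symbol. Since \eqref{eq:def} covers both symbols, we may suppose that the symbol is $0$.

Let $z$ consist of the zeros of $y_1$ inside these intervals and the ones of $y_1[0,T]$ outside them. Then
\[
2|z|-T\ge24k^2h\nu-O(g)T-c_0.
\]
For $j\ge2$, start $y_j$ at a uniformly random one. Allot to each successive piece of $z$ a stretch of $y_j$ with as many ones as the piece has symbols. Pieces made of ones fit exactly. Each of the $\nu$ pieces made of zeros fits up to the deficit at the start of its stretch. That start is a uniformly random one, so by \eqref{eq:def} the expected deficit is at most $7h$.

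Shortening these pieces gives a common subsequence of expected length at least $|z|-7kh\nu$. It uses length $T$ of $y_1$ and length at most $(2+O(g))|z|+c_0$ of each other string. By (i),
\[
|z|-7kh\nu\le|z|-\lambda_1(2|z|-T)+O(g)T+c_0.
\]
Since $24k^2h\lambda_1\ge8kh$, we get $kh\nu\le O(g)T+c_0$. Now let $T\to\infty$.
\end{proof}

We edit the strings to remove all large imbalances. Cut each period into equal cells of length between $\ell/4$ and $\ell/2$. By Lemma~\ref{lem:flags}, only an $O(g/\eta)$ fraction of the cells contain an interval of imbalance at least $12k^2h$. Replace each such cell by a balanced, finely alternating word of the same length. A period now has imbalance $O(g/\eta)w$. Cancel it by appending to each period a finely interleaved word of density $(1\pm\eta)/2$ and length $O(g/\eta^2)w$. The new strings are balanced, and the editing has three effects.

First, every interval of length at most $10\ell$ has imbalance $O(k^2h)$, which is at most $k^3h$. Since $k^3h$ is much smaller than $\ell$, this covers every stretch with at most $3\ell$ ones.

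Second, only an $O(g/\eta^2)$ fraction of each string is new. So (i) still holds after adding $O(g/\eta^2)$ to every price. For balanced strings, $|I_j|=2\cdot1(y_j[I_j])\pm c_0$. Normalizing the prices to have sum $1$ gives (S1), because $O(kg/\eta^2)\le g'$.

Third, the law of a random window of length $3\ell$ changes by $O(g/\eta^2)$ in total variation. Hence $\dfc_{1,a}(y_1)\ge h/4$, that is, $\E(D_1(u)-D_1(u+a))^+\ge h/2$.

Now rescale all lengths so that $k^3h=1$. Then $\ell=h/\eta=k^{770}$, and (S1), (S2) and (S3) hold. By (iii) and the third effect, the laws of $D_j(u+r)-D_j(u)$ for different $j$ are within total variation distance $g'$ when $r\le\ell$. So (S4) follows from the next lemma, which completes the proof of Lemma~\ref{lem:struct}.

\subsection{There is no fine oscillation}

\begin{lemma}\label{lem:smooth}
If (S1) and (S2) hold, then $\E|D_1(u+r)-D_1(u)|=O(k^{-11.5})$ for $0\le r\le2k$.
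\end{lemma}
\begin{proof}
Put $N=k^{110}$, $\rho=\ell/N=k^{660}$, $Q=5k$ and $\delta=k^{-80}$.

\paragraph{Step 1: Rounds.}
We build a common subsequence in rounds. Suppose the pointers stand at positions $u_1,\dots,u_k$, and define
\[
e_j(s)=D_j(u_j+s)-D_j(u_j),\qquad f_j(s)=s+e_j(s),\qquad\bar f_j(v)=\inf\{s\ge0:f_j(s)\ge v\}.
\]
Thus $f_j(s)$ is the amount of zeros passed while reading the next $s$ ones. By (S2), both $f_j$ and $\bar f_j$ are within $1$ of the identity on $[0,2\ell]$. For $0\le s<t\le\ell+\rho$, we can embed $1^s0^{t-s}1^{2\ell-t}$ while advancing pointer $j$ by $2\ell+K_j(s,t)$, where
\[
K_j(s,t)=\bar f_j(t+e_j(s))-t\in[-2,2].
\]
Let $K=\sum_j\lambda_jK_j$. If $K(s,t)<-1/\rho$ for some $s<t$, call the round \emph{profitable} and use that word. Otherwise use $1^\ell$. All fractions of rounds below refer to the limit of many rounds. By (S1), the fraction of profitable rounds is $O(g'\ell\rho)=O(1/\rho)$.

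\paragraph{Step 2: In most rounds $K$ is nearly zero.}
For $0\le i\le N$, let $J_i=[i\rho,(i+1)\rho]$, and let $d_i$ be the average of $\sum_j\lambda_jD_j(u_j+s)$ over $s\in J_i$. The graphs of $f_j$ and $\bar f_j$ are mirror images and lie within $1$ of the diagonal. Comparing areas, for $i\ge1$ and $|e|\le1$ the average of $\bar f_j(t+e)-t$ over $t\in J_i$ equals $e$ minus the average of $e_j$ over $J_i$, up to $O(1/\rho)$. Hence
\begin{equation}\label{eq:mean}
\text{the average of $K$ over $J_i\times J_{i'}$ is }d_i-d_{i'}\pm O(1/\rho)\qquad(i<i').
\end{equation}
In an unprofitable round $K\ge-1/\rho$, so $d_{i'}\le d_i+O(1/\rho)$ whenever $i<i'$. Put $\Gamma=d_0-d_N$. It follows that $\Gamma\ge-O(1/\rho)$, and that the average of $|K|$ over each $J_i\times J_{i'}$ is at most $\Gamma+O(1/\rho)$.

The quantity $d_0$ stays bounded from round to round, because the $D_j$ are periodic. It drops by exactly $\Gamma$ in an unprofitable round, and changes by at most $1$ in a profitable one. So $\Gamma$ has average at most $O(1/\rho)$ over the unprofitable rounds. Call a round \emph{quiet} if it is unprofitable and $\Gamma\le\rho^{-1/2}$. By Markov's inequality, all but an $O(\rho^{-1/2})$ fraction of the rounds are quiet.

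\paragraph{Step 3: The rank argument.}
Fix a quiet round. For $\rho\le s\le t\le\ell$, put
\[
G(s,t)=\int_0^Q\Big(1-\frac xQ\Big)K(s,t+x)\,dx.
\]
Choose $s_i\in J_i$ uniformly and independently for $1\le i<N$. By Step 2, $\E|G(s_i,s_{i'})|=O(Q\rho^{-1/2})$ for $i<i'$. So all these values have magnitude at most $\delta$, except with probability $O(N^2Q\rho^{-1/2}/\delta)$.

We can write $G(s,t)=\sum_j\lambda_j\alpha_j(t,e_j(s))$, where
\[
\alpha_j(t,e)=\int_0^Q\Big(1-\frac xQ\Big)\big(\bar f_j(t+x+e)-t-x\big)\,dx.
\]
For $|e|\le1$ we have $|\alpha_j|\le Q$. Since $\bar f_j$ is monotone and within $1$ of the identity, $\alpha_j$ is $2Q$-Lipschitz in $e$.

Use coordinates $(j,e)$ with $e\in\delta\mathbb Z\cap[-1,1]$. There are $d\le3k/\delta$ of them. Let $v_i$ be the indicator vector of the $k$ pairs $(j,e_j(s_i))$, with $e_j(s_i)$ rounded to this grid. Let $w_i$ have entries $\lambda_j\alpha_j(s_i,e)$. Then $\langle v_i,w_{i'}\rangle$ is within $2Q\delta$ of $G(s_i,s_{i'})$ for $i\le i'$, and all norms are $k^{O(1)}$.

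Outside the exceptional event, Lemma~\ref{lem:rank} applies with $\eps=3Q\delta$. It gives $|G(s_i,s_i)|=O(Q\delta\sqrt N)$ for all but $O(d\log k)$ indices $i$. Since always $|G|\le Q$, the average of $|G(s,s)|$ over $s\in[\rho,\ell]$ is
\begin{equation}\label{eq:diag}
O\Big(Q\delta\sqrt N+\frac{Qd\log k}N+\frac{N^2Q^2}{\delta\sqrt\rho}\Big)=O(k^{-24}).
\end{equation}

\paragraph{Step 4: The diagonal of $G$ measures oscillation.}
Let $\Delta_j(s,x)=e_j(s+x)-e_j(s)$, and let $P(x)=\frac12((Q-x)^+)^2$. For $x'>0$,
\[
K_j(s,s+x')=\int_0^\infty\mathbf1[x+\Delta_j(s,x)<x']\,dx-x'.
\]
Multiply by $Q-x'$ and integrate over $x'\in[0,Q]$. Since $x+\Delta_j(s,x)\ge0$, we get
\begin{align*}
Q\,\alpha_j(s,e_j(s))&=\int_0^\infty\big(P(x+\Delta_j(s,x))-P(x)\big)\,dx\\
&\ge\frac12\int_0^{Q-1}\Delta_j(s,x)^2\,dx-\int_0^Q(Q-x)\Delta_j(s,x)\,dx.
\end{align*}
The inequality holds because $P$ is convex, $P''=1$ below $Q$, and $|\Delta_j|\le1$ on $[0,Q]$. For $x\le Q$, the average of $\Delta_j(s,x)$ over $s\in[\rho,\ell]$ telescopes to $O(Q/\ell)$. Now sum over $j$ with weights $\lambda_j$, and use \eqref{eq:diag} and $\lambda_1\ge1/k$. This shows that $\Delta_1(s,x)^2$ has average $O(k^{-23})$ over $s\in[\rho,\ell]$ and $x\in[0,Q-1]$.

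The ranges $[u_1+\rho,u_1+\ell]$ of the quiet rounds are disjoint. They cover all but an $O(1/N+\rho^{-1/2})$ fraction of the positions passed by pointer $1$, and $\Delta_1^2\le1$ elsewhere. So by Cauchy--Schwarz, $\omega(x)=\E|D_1(u+x)-D_1(u)|$ has average $O(k^{-11.5})$ over $x\in[0,Q-1]$. Finally, $\omega(r)\le\omega(x)+\omega(x+r)$, and we average this over $x\in[0,2k]$.
\end{proof}

\section{Letting the strings vote}\label{sec:vote}

Both proofs in this section rest on one observation. If $(u_1,\dots,u_k)$ is uniform on a product of circles, and we add to $u_j$ any measurable function of the other coordinates, then the result is again uniform.

\subsection{Deletions}

\begin{proposition}\label{prop:del}
For sufficiently large $k$, no strings satisfy (S1)--(S4).
\end{proposition}
\begin{proof}
Let $\zeta_j(u)=D_j(u+a)-D_j(u)$. Then $|\zeta_j|\le1$ by (S2), and $\E\zeta_j=0$ by periodicity. By (S3), $\E\zeta_1^2\ge k^{-6}/4$. Write $\omega=k^{-11}$ and fix $\theta\in[-k,k]$.

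Start the pointers at independent random positions, and repeat the following round. For $j=1,\dots,k$ in turn, advance pointer $j$ by
\[
V_j=\Big(\sum_{i\ne j}\zeta_i(\text{current position of pointer }i)-\theta\Big)^+\le2k.
\]
Then advance every pointer by $a$. The positions are independent and uniform after each of these moves.

Consider one round, starting at $(u_1,\dots,u_k)$. Put $S=\sum_i\zeta_i(u_i)$ and $V_j^0=(S-\zeta_j(u_j)-\theta)^+$. Then $\E V_j=\E V_j^0$, and $V_j$ is independent of $u_j$. Hence (S4) gives
\begin{equation}\label{eq:err}
\E|D_j(u_j+c+V_j)-D_j(u_j+c)|\le\omega\qquad\text{for }c\in\{0,a\}.
\end{equation}
In particular,
\[
\E|V_j-V_j^0|\le\sum_{i<j}\E|\zeta_i(u_i+V_i)-\zeta_i(u_i)|\le2k\omega.
\]

If $S\le\theta$, we match $a$ ones, which fit in every string. If $S>\theta$, we try to match $a+S-\theta$ zeros. The stretch passed by pointer $j$ contains
\[
a+V_j+\zeta_j(u_j)+\big(D_j(u_j+a+V_j)-D_j(u_j+a)\big)
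\]
zeros, and $V_j^0+\zeta_j(u_j)\ge S-\theta$. By \eqref{eq:err}, the expected shortfall in string $j$ is at most $(2k+1)\omega$. So the round adds at least $a+\E(S-\theta)^+-3k^2\omega$ to the expected length of the common subsequence. Applying (S1) to many rounds gives
\[
a+\E(S-\theta)^+-3k^2\omega\le(1+g')\Big(a+\sum_j\lambda_j\E(S-\zeta_j-\theta)^+\Big).
\]
Average this inequality over $\theta\in[-k,k]$. For $|x|\le k$, the average of $(x-\theta)^+$ is $(x+k)^2/(4k)$. By independence, $\E(S+k)^2-\E(S-\zeta_j+k)^2=\E\zeta_j^2$. Therefore
\[
\frac{k^{-8}}{16}\le\sum_j\frac{\lambda_j\E\zeta_j^2}{4k}\le3k^2\omega+g'(\ell+2k)\le4k^{-9},
\]
which is false for large $k$.
\end{proof}

\subsection{Insertions}

The next strategy is a variant of the Majority-Merge heuristic (see \cite{JL95}). It moves only when the vote is as close as possible, which makes it treat all strings equally.

\begin{proposition}\label{prop:ins}
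Let $k=2m+1\ge3$. If in a family of codes of positive rate any $k$ distinct codewords have SCS at least $\alpha n$, then $\alpha\le2k/(k+1)$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:model}(b) with $\tau<1/(4k)$. Suppose first that some symbol has density below $1/(4k)$ in $y_1$. Take $T$ copies of the other symbol, and insert the rare symbols of each $y_j[0,T]$ where they are needed. This is a common supersequence of length at most $3T/2+c_0$. So $\alpha-\tau\le\frac32\le2k/(k+1)$.

Otherwise, start the pointers at independent random points and fix a small $\eps>0$. In one round, for $j=1,\dots,k$ in turn, advance pointer $j$ by length $\eps$ if exactly $m$ of the other pointers currently see a $1$. The pointers remain independent and uniform. Pointer $j$ moves with some probability $P_j$. All densities are within $\tau$ of a number in $[\frac1{4k},1-\frac1{4k}]$, so $P_i/P_j\to1$ as $\tau\to0$.

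Except with probability $c_0\eps$, no pointer is within $\eps$ of the end of a run. In that case either no pointer moves, or the vote is $m+1$ to $m$ and exactly the majority moves. A single run of length $\eps$ then covers everything passed in the round. In the exceptional case, length $k\eps$ suffices. So the supersequence grows in expectation by at most $\eps\sum_jP_j/(m+1)+c_0\eps^2$ per round.

Apply Lemma~\ref{lem:model}(b) to many rounds and let $\eps\to0$. We get
\[
\sum_j\lambda_jP_j\le\frac1{m+1}\sum_jP_j.
\]
Letting $\tau\to0$ gives $\alpha\le k/(m+1)=2k/(k+1)$.
\end{proof}

\section{The codes}\label{sec:codes}

Fix $k$ and a large integer $B$, and choose an integer $M>4^B$. A word in $[M]^N$ has LCS at least $N/B$ with at most $4^NM^{N-N/B}$ words. So a greedy choice gives an outer code in $[M]^N$ of positive rate in which distinct words have LCS less than $N/B$.

Put $w=2B^{2M+2}$. Replace each outer symbol $i$ by the \emph{block} $(0^r1^r)^{w/(2r)}$ with \emph{run length} $r=B^{2i}$. The result is a binary code of length $n=Nw$ and positive rate. Note that a substring of a block has imbalance at most $r$.

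Let $x_1,\dots,x_k$ be distinct codewords. Let $z$ be a common subsequence or supersequence with $|z|\le2n$, and fix the $k$ embeddings. Cut $z$ whenever some $x_j$ enters a new block, and cut further so that each piece has length at most $w$. This gives at most $(k+2)N$ pieces, which we call \emph{phases}. In a phase $P$, each $x_j$ has one current block and some number $c_j(P)$ of matched letters.

\begin{lemma}\label{lem:clash}
For $i\ne j$, the sum of $\min(c_i(P),c_j(P))$ over the phases in which the current blocks of $x_i$ and $x_j$ have the same run length is at most $2n/B$.
\end{lemma}
\begin{proof}
Take the first such phase. The phases that use either of its two blocks contribute at most $2w$. Remove them and repeat. The chosen pairs of blocks form a common subsequence of the two outer words, so there are at most $N/B$ steps.
\end{proof}

\begin{proposition}\label{prop:codedel}
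$\LCS(x_1,\dots,x_k)\le\big(\frac k{2k-1}+O(k^2/B)\big)n$.
\end{proposition}
\begin{proof}
Here $c_j(P)=|P|$. By Lemma~\ref{lem:clash}, the phases with a repeated run length have total length at most $k^2n/B$. Consider any other phase $P$, and let $r$ be the largest current run length. Then $P$ has at most $w/r$ runs, and it spans at least $|P|$ letters of that block.

In each other block, a run of $P$ of length $t$ spans at least $2t-r/B^2$ letters. So $P$ spans at least $2|P|-w/B^2$ letters there. The $k$ spans of $P$ therefore add up to at least $(2k-1)|P|-kw/B^2$. The spans of all phases add up to at most $kn$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:codeins}
Let $\mathcal H=\sum_{i=1}^{k-1}1/i$. Then
\[
\SCS(x_1,\dots,x_k)\ge\Big(\frac{2k}{k+1+\mathcal H/4}-O(k/B)\Big)n.
\]
For $k=3$, the SCS is at least $(\frac32-O(1/B))n$.
\end{proposition}
\begin{proof}
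In each phase, among strings with the same current run length, keep only one with the largest $c_j(P)$. By Lemma~\ref{lem:clash}, this discards at most $k^2n/B$ matched letters in total. Fix a phase $P$, and number the $k'\le k$ kept strings so that their run lengths are $r_1>\dots>r_{k'}$.

Put $L_0=Br_1$ and $L_j=r_j/B$ for $j\ge1$, so that $L_{j-1}\ge Br_j$. Pad $P$ with at most $L_0\le w/B$ letters to make its length a multiple of $L_0$. Partition it into nested \emph{cells} of lengths $L_0,\dots,L_{k'}$. For a uniformly random letter of $P$, let $(1+m_j)/2$ be the density of ones in its cell of length $L_j$. Then $m_0,\dots,m_{k'}$ is a martingale in $[-1,1]$.

Inside a cell of length $L_{j-1}$, the numbers of matched ones and matched zeros of $x_j$ differ by at most $r_j\le L_{j-1}/B$. So we may count its matched ones with weight $1-m_{j-1}$ and its matched zeros with weight $1+m_{j-1}$, at a total error of $O(w/B)$. The cells of length $L_j$ that meet two runs of $x_j$ have total length $O(w/B)$. In every other cell of length $L_j$, the string $x_j$ uses only one symbol. Hence
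\begin{align*}
c_j(P)&\le\frac{|P|}2\,\E\max\big\{(1-m_{j-1})(1+m_j),\,(1+m_{j-1})(1-m_j)\big\}+O(w/B)\\
&=\frac{|P|}2\big(1-\E m_{j-1}^2+\E|m_j-m_{j-1}|\big)+O(w/B).
\end{align*}
Let $\sigma_j^2=\E(m_j-m_{j-1})^2\le1$. Then $\E m_{j-1}^2\ge\sum_{i=1}^{j-1}\sigma_i^2$, so
\[
\sum_{j=1}^{k'}\big(\E|m_j-m_{j-1}|-\E m_{j-1}^2\big)\le\sum_{j=1}^{k'}\big(\sigma_j-(k'-j)\sigma_j^2\big)\le1+\frac{\mathcal H}4.
\]
Summing over all phases gives $kn\le\frac12|z|(k+1+\mathcal H/4)+O(k^2n/B)$. This is the first claim.

For $k=3$, we show that the kept strings have at most $2|P|+O(w/B)$ matched letters in $P$. This is trivial if $k'\le2$. Otherwise, cut $P$ whenever $x_1$ or $x_2$ enters a new run. This gives at most $2w/r_2$ pieces $P'$.

If the two current runs have different symbols, then $x_1$ and $x_2$ together match at most $|P'|$ letters, and $x_3$ matches at most $|P'|$. If both have symbol $1$, say, then they together match at most $2\cdot1(P')$ letters, and $x_3$ matches at most $2\cdot0(P')+r_3$. In either case the total is at most $2|P'|+r_3$. Summing over pieces and phases gives $3n\le2|z|+O(n/B)$.
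\end{proof}

\section{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:del}]
Proposition~\ref{prop:codedel} with $B\to\infty$ gives $p_L\ge1-\frac{L+1}{2L+1}=\frac12-\frac1{4L+2}$. Lemma~\ref{lem:struct} and Proposition~\ref{prop:del} give $p_L\le\frac12-(L+1)^{-4000}$ for all sufficiently large $L$. Since $p_L$ is nondecreasing, a larger exponent $A$ covers every $L\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ins}]
Proposition~\ref{prop:codeins} gives $\gamma_2\ge\frac12$. It also gives $\gamma_L\ge1-(2+\mathcal H/2)/(L+1)$, and $\mathcal H\le1+\ln L$. Proposition~\ref{prop:ins} gives $\gamma_L\le1-2/(L+2)$ for even $L$, and in particular $\gamma_2\le\frac12$. For odd $L$, use $\gamma_L\le\gamma_{L+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:q}]
Suppose a $q$-ary code of positive rate is list decodable with list size $L$ from a fraction $p>1-2/q$ of deletions. Pass to a subcode whose words have the same two most frequent symbols. In each word, keep the first $\lceil2n/q\rceil$ occurrences of these symbols. This map is at most $L$-to-one, so its image is a binary code of positive rate. Any $L+1$ of its words have LCS below $(1-p)n$. Hence $p_L\ge1-(1-p)q/2$, and we apply Theorem~\ref{thm:del}.
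\end{proof}

\section{Conclusion and open questions}

The following problems remain.
\begin{itemize}
\item What is the true exponent for deletions? We expect that $\frac12-p_L=\Theta(1/L)$. Most of our loss comes from Lemma~\ref{lem:smooth}, and we did not optimize the constants.
\item Is the logarithm in Theorem~\ref{thm:ins} necessary? In Proposition~\ref{prop:codeins} it comes from many different oscillation scales, while the strategy of Proposition~\ref{prop:ins} looks only at the current symbols.
\item How large can a code be just beyond the threshold? Our argument shows only that its rate tends to zero. For $L=1$, a quasi-polynomial bound is known near deletion fraction $\frac12$ \cite{GHL22}.
\item What list size is needed when insertions and deletions occur together, near the boundary of the region found in \cite{GHS20}?
\end{itemize}

\end{document}
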